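# Patched eigenvarieties and monodromy at $\ell=p$ for $\mathrm{GL}(n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a regular algebraic cuspidal automorphic representation of $\mathrm{GL}_n$ over a CM or totally real field, with $p$-adic Galois representation $\rho_\pi$. We prove local–global compatibility at the places above $p$, including the monodromy operator, whenever $\rho_\pi$ is strongly irreducible. There is no hypothesis on self-duality, slopes or the residual representation. The result is unconditional for $n=2$, and for $n=3$ over totally real fields. In particular, a Steinberg component at $p$ forces maximal monodromy, as is needed to define Fontaine–Mazur $\mathcal L$-invariants. The proof uses variation of the weight on a patched eigenvariety to pass between components of a semistable deformation space.

## 1. Introduction

Let $F$ be a CM or totally real field, and let $\pi$ be a regular algebraic cuspidal automorphic representation of $\mathrm{GL}_n(\mathbb A_F)$. Fix $\iota:\overline{\mathbb Q}_p\cong\mathbb C$, and let $\rho_\pi$ be the semisimple Galois representation attached to $\pi$ in [HLTT16, Sch15]. This paper determines the monodromy operator of $\rho_\pi$ at the places above $p$.

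### 1.1. Local–global compatibility at $p$

For $v\mid p$, one expects
$$\mathrm{WD}(\rho_\pi|_{G_{F_v}})^{\text{F-ss}}\cong\iota^{-1}\mathrm{rec}^T(\pi_v).\tag{1.1}$$
This is known when $\pi$ is polarizable; see [Car14]. In general $\rho_\pi$ is constructed as a $p$-adic limit, and monodromy can degenerate in a limit.

A'Campo, Hevesi, Thorne and Whitmore [AHTW26a] recently proved that $\rho_\pi$ is de Rham with the expected weights. They also proved (1.1) after forgetting $N$, and showed that $N$ is no larger than predicted. This leaves open, for example, whether a Bianchi newform that is Steinberg at $v$ could have a crystalline Galois representation.

Call a representation *strongly irreducible* if it is irreducible on every open subgroup.

**Theorem A.** *If $\rho_\pi$ is strongly irreducible, then (1.1) holds for every $v\mid p$.*

**Corollary B.** *The isomorphism (1.1) holds for all $p$ and all $v\mid p$ if $n=2$, or if $n=3$ and $F$ is totally real. It also holds whenever $n$ is prime and $\rho_\pi$ is irreducible.*

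### 1.2. Application to $\mathcal L$-invariants

Barrera Salazar, Graham and Williams [BGW26, Theorem B] compare automorphic and Fontaine–Mazur $\mathcal L$-invariants for $p$-ordinary $\pi$ over $\mathbb Q$ with $\pi_p$ Steinberg. Their hypothesis (d) is that the extension class $*_c$ of $\rho_\pi|_{G_{\mathbb Q_p}}$ at a simple root is non-split. They observe that their result then gives the predicted monodromy. This deduction also needs the non-abelian Leopoldt conjecture, a tangent vector hypothesis and residual hypotheses. Theorem A gives the monodromy directly, in any weight.

**Corollary C.** *Suppose that $\rho_\pi$ is strongly irreducible and that $\pi_v$ is an unramified twist of the Steinberg representation, where $v\mid p$. Then $\rho_\pi|_{G_{F_v}}$ is semistable with $N^{n-1}\neq0$. In the setting of [BGW26, Theorem B], every $*_c$ is then non-crystalline. So all the Fontaine–Mazur $\mathcal L$-invariants are defined, and hypothesis (d) is automatic.*

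Theorem A also supplies, at the $p$-adic places, the genericity assumed in the adjoint Selmer group theorem of [AHTW26b]. We do not remove the irreducibility hypothesis in general, and we prove nothing about the non-abelian Leopoldt conjecture.

### 1.3. Strategy and earlier work

Patching shows that automorphic points fill out a union of components of a semistable deformation space. If the monodromy were too small, an automorphic component would meet a non-automorphic one in codimension one. We show that the two lie in a single irreducible trianguline deformation space. The patched eigenvariety fills out this space, and specialising the weight gives a contradiction.

The main difficulty is that $\pi$ may have critical slope. We overcome it by moving to a patched point with general Hodge filtration. This requires local–global compatibility for patched overconvergent classes in every degree, including torsion families (Theorem 5.1).

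Several ideas come from earlier work.

- Patching in positive defect is due to Calegari–Geraghty [CG18]. Patching at a characteristic zero point with a discriminant operator follows [Pan22, NT23, AHTW26b].
- Linking components through a larger irreducible space is in the spirit of Taylor [Tay08] and Geraghty [Ger19]. Local irreducibility of trianguline spaces was used for classicality by Breuil–Hellmann–Schraen [BHS19].
- Degree shifting in the boundary of $U(n,n)$, including the use of the centre, comes from [ACC+23]. McDonald [McD25] applied it to unpatched eigenvarieties under residual hypotheses. Our version depends on the vanishing theorem of [AHTW26a].

For monodromy at places away from $p$, see [AN20, Mat23].

## 2. Set-up

Let $n\ge2$ and $\rho=\rho_\pi$. We work over a finite extension $E/\mathbb Q_p$, enlarged when necessary, with integers $O$ and uniformiser $\varpi$. The cyclotomic character $\varepsilon$ has Hodge–Tate weight $-1$. The *type* of a Weil–Deligne representation is the Jordan type of $N$, and partitions are ordered by dominance.

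### 2.1. Reductions

The representation $\pi_v$ is generic. Among Frobenius-semisimple parameters with a given semisimplification, the generic one forms the dense orbit, and all others have strictly smaller type. By [AHTW26a], it therefore suffices to show that the two sides of (1.1) have the same type.

Types are unchanged by base change, and strong irreducibility ensures that solvable base changes of $\pi$ are cuspidal. We use [CHT08, Lemma 4.1.2] first to enlarge the local fields, and then to make a large extension split at $p$. So we may assume the following.

**Set-up 2.1.** The field $F$ is imaginary CM and contains an imaginary quadratic field in which $p$ splits. Put $f=[F^+:\mathbb Q]$. For all $w\mid p$, the representation $\pi_w$ has Iwahori-fixed vectors, and $d_w=[F_w:\mathbb Q_p]$ satisfies
$$n^2\le d_w<f/n^2.$$

Thus $\rho$ is semistable above $p$, with Hodge–Tate weights $h_{1,\tau}<\dots<h_{n,\tau}$.

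### 2.2. Cohomology and coefficients

We use the following notation.

- $V_\lambda$ is the algebraic coefficient system of $\pi$.
- $S$ consists of all places above a finite set of primes. This set contains $p$, an auxiliary prime, and the primes where $F$ or $\pi$ ramifies.
- $K$ is a level with $\pi^K\ne0$, Iwahori above $p$ and hyperspecial outside $S$. We take $K$ and its image in $\mathrm{PGL}_n$ to be neat, and the units in $K$ to act trivially on $V_\lambda$.
- $X_K$ is the locally symmetric space, and $\overline X_K$ is its quotient by the archimedean centre. The map $X_K\to\overline X_K$ is a principal bundle under a torus of dimension $f-1$, and $\dim\overline X_K=(n^2-1)f$.
- $\widetilde G=U(n,n)$ has Siegel parabolic $P=MU$, where $M=\mathrm{Res}_{F/F^+}\mathrm{GL}_n$. Its locally symmetric spaces $\widetilde X$ have complex dimension $b=n^2f$.

Let $R$ be a standard parabolic of $\mathrm{GL}_a/F_w$ with radical $N_R$. Let $W$ be an algebraic representation of its Levi, twisted by a character close to $1$. Consider the $W^\vee$-valued functions on $N_R(\mathcal O_w)$ given by one convergent power series in $\mathbb Z_p$-coordinates. We write $\mathbf D^R(W)$ for the dual space [Han17, BW20].

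The Iwahori subgroup acts on a lattice in $\mathbf D^R(W)$. So does the usual monoid $T^+$ of dominant diagonal elements central in the Levi. Let $U_p$ be the compact Hecke operator attached to an element that contracts $N_R(\mathcal O_w)$ into $pN_R(\mathcal O_w)$.

For $R=B$, a weight and a finite slope eigensystem determine a *parameter* $\delta=(\delta_1,\dots,\delta_a)$ of characters of $F_w^\times$. We normalise it so that a classical eigenvector has $\delta_i=z^{-h_i}\mathrm{unr}(\alpha_i)$. Here $(\alpha_i)$ is the corresponding ordering of Frobenius eigenvalues, and $z^k=\prod_\tau\tau^{k_\tau}$.

For a place $\bar v\mid p$ of $F^+$, let $\Xi(\bar v)$ be the multiset of weights of $V_\lambda\otimes\bigwedge^\bullet(\mathfrak g/\mathfrak b)$ at the two places $v,v^c$ above $\bar v$. It contains $\lambda$ exactly once. For $\xi\in\Xi(\bar v)$, let $\mathbf D(\bar v,\xi)$ be $\mathbf D^B(\xi\kappa)$ at $v,v^c$, and $V_\lambda$ at the other $p$-adic places. Here $\kappa$ is the universal character near $1$ of $T(\mathcal O_v)\times T(\mathcal O_{v^c})$ that is trivial on the centre. It has $2(n-1)d_v$ parameters.

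**Facts 2.2.**

(A) [Sch15, §§IV.3, V.1, V.4] Modulo an ideal of nilpotence degree bounded in terms of $n$ and $f$, the spherical Hecke algebra of $H^*(X_{K'},O/\varpi^k)$ carries a continuous $n$-dimensional Galois determinant. It has the usual Frobenius polynomials, and is unramified outside the places above the bad rational primes. The same holds for $\widetilde X$ in dimension $2n$. Applied to Levi subgroups, this shows that finite slope eigensystems in the boundary cohomology of $X_K$ have reducible Galois representations (cf. [NT16, §4]).

(B) [AHTW26a, §2] Let $\ell_1\ne p$ split completely in $F$, and take the level hyperspecial at $\ell_1$. In terms of Satake parameters, put
$$\Delta=\prod_{\bar v\mid\ell_1}\prod_{i\ne j}(X_i/X_j-\ell_1).$$
There is a non-zero integer $C$ such that a power of $C\Delta$ kills $H^i(\widetilde X,O/\varpi^k)$ for $i<b$, and $H^i_c(\widetilde X,O/\varpi^k)$ for $i>b$. Both $C$ and the power depend only on $n,F,\ell_1$. (The theorem is stated for the similitude group, in whose Shimura variety $\widetilde X$ is open and closed at small level.) By Hochschild–Serre, it extends to our torsion local systems.

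(C) [ACC+23, Theorem 2.3.3] Cohomological cuspidal representations of $\widetilde G$ have Galois representations with the expected Hodge–Tate weights. These satisfy local–global compatibility above every prime, including $p$, that splits in an imaginary quadratic subfield of $F$.

(D) By Franke's theorem, strong multiplicity one and [BW00], only $\pi$ contributes to the localisation of $H^*(\overline X_K,V_\lambda)$ at its eigensystem. This localisation is non-zero and lies in $\ell_0+1$ consecutive degrees, where $\ell_0=(n-1)f$.

## 3. Local deformation spaces

Let $L/\mathbb Q_p$ have degree $d\ge n^2$ and residue cardinality $q$. Write $D(r)$ for the $(\varphi,\Gamma)$-module of a representation $r$ of $G_L$, and $\mathcal R(\delta)$ for rank one modules.

If $r$ is semistable, its Weil–Deligne representation is a pair $(\varphi,N)$ with $N\varphi=q\varphi N$. Stable full flags correspond to triangulations. A flag is *non-critical* if it is in general position with every Hodge filtration; its parameter is then $(z^{-h_i}\mathrm{unr}(\alpha_i))_i$.

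### 3.1. Two closed conditions

**Definition 3.1.** A pair $(r,\delta)$ of rank $a$ is *weakly trianguline* if:

- the Sen weights of $r$ are those of the $\delta_i$;
- there is a triangulation $\mathrm{Fil}$ of $D(r)$ with non-zero maps $\mathcal R(\delta_1\cdots\delta_c)\to\det\mathrm{Fil}_c$ for all $c$, and the map for $c=a$ is an isomorphism.

This property is preserved by twisting and by duality.

**Lemma 3.2.**

(i) *Let $(r,\delta)$ be a family over a reduced rigid space. Suppose that, at a Zariski-dense set of points, $D(r)$ has a triangulation with parameter $\delta$ and each $H^0(\bigwedge^cD(r)\otimes(\delta_1\cdots\delta_c)^{-1})$ is a line. Then every fibre is weakly trianguline.*

(ii) *If $(r,\delta)$ is weakly trianguline, then so is $(\mathrm{gr}\,r,\delta)$ for any filtration of $r$. The new triangulation can be taken compatible with the direct sum decomposition.*

(iii) *If $r$ is semistable and $(r,\delta)$ is weakly trianguline, then $\delta_i=z^{-k_i}\mathrm{unr}(\alpha_i)$, where the $\alpha_i$ are the eigenvalues of $\varphi$. If all stable flags are non-critical, then $k=h$, and $\delta$ is the parameter of a triangulation.*

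*Proof.* (i) Apply [KPX14, Theorem 6.3.9] to the exterior powers. After a proper birational modification, we obtain locally maps $\mathcal R(\delta_1\cdots\delta_c)\to\bigwedge^cD(r)$ that are non-zero at every point. They satisfy the Plücker and incidence relations on a dense set, hence everywhere. At each point they define a flag, whose saturation is the required triangulation. The Sen polynomial is analytic, so its identity also extends.

(ii) Take the saturations of the flags induced on the graded pieces. Then $\det\mathrm{Fil}_c$ injects into the product of their determinants.

(iii) A non-zero map $\mathcal R(\delta)\to\mathcal R(\delta')$ exists exactly when $\delta/\delta'=z^k$ with $k\ge0$. This gives the shape of $\delta$. In the non-critical case it also gives $k_1+\dots+k_c\le h_1+\dots+h_c$ at each embedding. Since $k$ is a permutation of $h$, we get $k=h$. ∎

The next lemma is close to results of [WE18] and [AHTW26a, §3].

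**Lemma 3.3.** *Let $G_L\to\mathfrak F$ be a continuous map to a topologically finitely generated profinite group. Let $R^{\rm ps}$ be the deformation ring of a residual determinant of $\mathfrak F$. Consider pairs $(z,Q)$, where $z$ is a closed point of $\operatorname{Spec}R^{\rm ps}[1/p]$ and $Q$ is a monic polynomial. Require that the semisimple representation $r_z$ be semistable on $G_L$ with given weights, and that $Q$ be the characteristic polynomial of $\varphi$. Then the set of such pairs is Zariski closed.*

*Proof.* Take a component of the closure of the set of such $z$. Let $R$ be its normalisation in a finite extension over which the generic semisimple representation is defined. That representation contains a finite $R$-module $\mathcal V$ that spans it and has a continuous $\mathfrak F$-action.

The module $\mathcal V$ embeds in a product of semistable fibres. So its finite quotients are subquotients of semistable lattices with bounded weights.

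Choose a normal projective modification $Y\to\operatorname{Spec}R$ on which $\mathcal V$ becomes locally free modulo torsion. All characteristic zero fibres are semistable, by [Liu07]. By [BC08], their weights are constant on the connected space $Y^{\rm rig}$, and the coefficients of $Q$ are analytic. These coefficients are bounded, by weak admissibility. They descend to $(\operatorname{Spf}R)^{\rm rig}$, and lie in $R[1/p]$ by [dJ95, Theorem 7.3.6]. Our set is thus a finite union of images of graphs under finite maps. ∎

### 3.2. Intersections of semistable components

Let $r$ be semistable of rank $n$ with distinct weights $h$. Let $\mathcal X^{\rm st}$ be the germ at $r$ of the space of framed semistable deformations with fixed weights and determinant.

A *segment* is a set $\{\alpha,q\alpha,\dots,q^j\alpha\}$. Let $\mu$ be the largest type of a decomposition of the eigenvalues of $\varphi$ into segments. Call a point *good* if $\varphi$ is a regular (cyclic) matrix and all $\varphi$-stable flags are non-critical.

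**Proposition 3.4.**

(i) *$\mathcal X^{\rm st}$ is a complete intersection of dimension $n^2-1+dn(n-1)/2$. Each component has a generic type, and the type of $r$ is one of these. A general point of a component of type $\nu$ is good, and its eigenvalues form segments of lengths $\nu_i$ in distinct $q^{\mathbb Z}$-cosets.*

(ii) *If two components meet along an irreducible subspace of codimension one, then a general point of that subspace is good and has type $\nu<\mu$.*

*Proof.* By [Kis08, Proposition 3.3.1], up to smooth morphisms $\mathcal X^{\rm st}$ is the product of a flag variety with
$$\mathcal Y=\{(\varphi,N)\in\mathrm{GL}_n\times\mathfrak{gl}_n:N\varphi=q\varphi N\}.$$
Fixing the determinant only removes unramified twists.

The stratum $\mathcal Y_\nu$ of type $\nu$ fibres over a nilpotent orbit, and its fibres are torsors under the centraliser of $N$. So it is smooth and irreducible of dimension $n^2$. On it, the eigenvalues form segments of lengths $\nu_i$ with arbitrary initial terms. Since $\mathcal Y$ is defined by $n^2$ equations, (i) follows.

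A point of $\mathcal Y$ is singular only if there is a non-zero morphism from $(\varphi,N)$ to its Tate twist. This forces two segments to be *linked*: their union is a segment and neither contains the other.

The centraliser of $N$ is an extension of a product of general linear groups by a unipotent group. Hence each linking relation defines an irreducible divisor in $\mathcal Y_\nu$. A general point $y$ as in (ii) is general in such a divisor. In particular, its only repeated eigenvalues lie in the overlap of the two linked segments.

There is an $N$-equivariant map $j$ from one segment to the other that preserves eigenvalues and is bijective on the overlap. Then $(\varphi^{\rm ss}(1+j),N)$ lies in the same divisor and has regular Frobenius. Regularity is open, so $\varphi_y$ is regular. It has finitely many stable flags, and the Hodge filtration is general. Thus $y$ is good.

Finally, replace the linked segments by their union and intersection. This gives a decomposition of type $\nu'>\nu$. It specialises to a decomposition of the eigenvalues of $r$, so $\nu'\le\mu$. ∎

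### 3.3. Trianguline deformations

Let $y$ be a good point, with a triangulation $\mathrm{Fil}$ of parameter $\delta$. Since $\varphi$ is regular, the triangulation is *strict*: each $H^0((D/\mathrm{Fil}_{i-1})\otimes\delta_i^{-1})$ is a line.

Let $R^{\rm tri}$ classify framed deformations of $(r_y,\mathrm{Fil})$ with fixed determinant. By strictness, a deformation of $\mathrm{Fil}$ is determined by the deformations of $r_y$ and $\delta$. So $\operatorname{Spec}R^{\rm tri}$ is closed in the deformation space of the pair $(r_y,\delta)$.

**Proposition 3.5.**

(i) *$R^{\rm tri}$ is a normal domain of dimension $\dim\mathcal X^{\rm st}+(n-1)d$.*

(ii) *Consider the locus in $\operatorname{Spec}R^{\rm tri}$ where $\delta|_{T(\mathcal O_L)}$ is constant. Its image contains a formal component of $\mathcal X^{\rm st}$ at $y$ whose generic type is the type of $y$.*

*Proof.* (i) We may ignore the determinant, since twisting splits off a smooth factor of dimension $d+1$. Let $\mathcal T$ be a small neighbourhood of $\delta$ in the space of characters of $T(L)$. Its dimension is $n(d+1)$.

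We construct inductively spaces $\mathcal S_i\to\mathcal T$ classifying trianguline modules $D_i$ of rank $i$ with trivialised graded pieces. The complex $R\Gamma(D_i\otimes\delta_{i+1}^{-1})$ is perfect [KPX14]. Its fibres have no $H^0$, because the weights increase. Locally it is therefore $[F^1\to F^2]$, with
$$\operatorname{rk}F^1-\operatorname{rk}F^2=id,\qquad\operatorname{rk}F^2\le i.$$
The space $\mathcal S_{i+1}$ is the kernel of this map, inside the total space of $F^1$.

Counting equations, every component of $\mathcal S_n$ has dimension at least $n(d+1)+dn(n-1)/2$. The fibres over $\mathcal T$ have dimension at most $(d+1)n(n-1)/2$.

Where all $H^2(\mathcal R(\delta_i/\delta_j))$ with $i<j$ vanish, $\mathcal S_n$ is smooth of the expected dimension. The remaining locus lies over finitely many subspaces of $\mathcal T$ of codimension $d+1$. So its codimension is at least
$$d+1-n(n-1)/2\ge2.$$
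Thus $\mathcal S_n$ is a normal local complete intersection. Adding a framing and forgetting the $n$ trivialisations changes its completed local ring only by formal variables. This gives (i).

(ii) Let $B$ stabilise the flag at $y$. Consider semistable deformations with a stable flag, for which $N$ stays in the $B$-orbit of $N_y$. The variety of pairs $(\varphi,N)$ with $\varphi\in B$ and $N$ in this orbit is smooth of dimension $\dim B$. Hence this deformation space has dimension $\dim\mathcal X^{\rm st}$.

It maps finitely to $\mathcal X^{\rm st}$, because $\varphi_y$ is regular. Its image is therefore a component of the stated type. Since the flag is non-critical, these deformations are trianguline with $\delta|_{T(\mathcal O_L)}$ constant. ∎

## 4. Patched eigenvarieties

### 4.1. Auxiliary primes

**Lemma 4.1.** *There are $\sigma_1,\dots,\sigma_e\in G_{\mathbb Q}$, fixing $\mu_{p^\infty}$ and the Galois closure of $F$, such that:*

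- *$\rho$ has distinct eigenvalues at every $G_{\mathbb Q}$-conjugate of each $\sigma_j$;*
- *the map $H^1(G_{F,S},\mathrm{ad}^0\rho(1))\to\bigoplus_j\mathrm{ad}^0\rho/(\sigma_j-1)$ is injective.*

*Proof.* Let $F_\infty$ be cut out by $\mathrm{Ind}_F^{\mathbb Q}\rho\oplus\varepsilon$. The Lie algebra $\mathfrak h$ of its Galois group is reductive. The centre of $\mathfrak h$ acts on $\rho$ by scalars, so it acts non-trivially by scalars on $\mathrm{ad}^0\rho(1)$. Hence restriction to $F_\infty$ is injective on $H^1$.

On each conjugate of $\rho$, the derived algebra $[\mathfrak h,\mathfrak h]$ acts irreducibly. By Sen's theorem and regularity of the weights, it contains an element with distinct eigenvalues. So the elements $\sigma$ with the first property are Zariski dense in a connected group acting irreducibly on $\rho$. By Burnside's theorem, the matrices $\rho(\sigma)$ span $M_n(E)$.

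Let $c$ represent a non-zero class. We can now choose such a $\sigma$, and $\tau\in G_{F_\infty}$, with $\operatorname{tr}(c(\tau)\rho(\sigma))\ne0$. Then $c$ is detected by $\sigma$ or by $\tau\sigma$. Induction finishes the proof. ∎

Fix a prime $\ell_1$ outside $S$ that splits completely in $F$. We also need a twist $\psi=\varepsilon^{k_0}\psi_0^{k_1}$, where $\psi_0$ is a faithful character of $(\mathbb Z/\ell)^\times$ for a large prime $\ell$. Put
$$\rho_1=\rho\otimes\psi,\qquad\rho_2=\rho_1^{c,\vee}\otimes\varepsilon^{1-2n}.$$

Choose $k_0$ of large absolute value, with sign such that the twist of $\lambda$ is dominant for $\widetilde G$. We also require that the weights of the two blocks stay separated when $\lambda$ is replaced by any $\xi\in\Xi(\bar v)$.

Modify the $\sigma_j$ by inertia at $\ell$, so that each $\psi_0(\sigma_j)$ has order $\ell-1$. For large $\ell$, the values $\psi_0(p)$ and $\psi_0(\ell_1)$ also have large order. We can then choose $k_1$ so that:

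- **(G1)** $\rho_1$ and $\rho_2$ have no common eigenvalue at any conjugate of any $\sigma_j$;
- **(G2)** $\Delta$ is non-zero on the eigensystem of $\rho_1\oplus\rho_2$;
- **(G3)** for $w\mid p$ and $1\le k\le n$, no product of $k$ eigenvalues of $\varphi$ on $\rho_1$ equals such a product on $\rho_2$.

Indeed, there are boundedly many conditions, and each excludes a proportion of the $k_1$ that tends to zero with $1/\ell$. For (G2) we also use that $\pi$ is generic above $\ell_1$.

For $m\ge1$, choose $e$ distinct completely split primes congruent to $1$ modulo $p^m$, whose Frobenius elements tend to the $\sigma_j$ as $m\to\infty$. Let $Q_m$ be the set of all places above them. Its size $|Q|$ is independent of $m$.

### 4.2. Patched complexes

Let $K_0(Q_m)\subset K$ be Iwahori level at $Q_m$. For $\mathfrak q\in Q_m$, fix a surjection $k(\mathfrak q)^\times\to\mathbb Z/p^m$. Let $\chi_s$ be the character of the diagonal tori over these residue fields given by variables $1+s_{\mathfrak q,i}$, subject to $\prod_i(1+s_{\mathfrak q,i})=1$. There are $(n-1)|Q|$ free variables.

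Put $\Lambda=O[[s,\kappa]]$, with maximal ideal $\mathfrak m$. Let $C_m$ be the cellular cochain complex of the Borel–Serre compactification of $\overline X_{K_0(Q_m)}$, with coefficients in the lattice of $\mathbf D(\bar v,\xi)\otimes\chi_s$ modulo $\mathfrak m^m$. It is a complex of free $\Lambda/\mathfrak m^m$-modules in a fixed range of degrees. For a non-principal ultrafilter $\omega$, define
$$\mathbf P^\circ=\varprojlim_k\prod\nolimits_\omega C_m/\mathfrak m^k .$$

The terms of $\mathbf P^\circ$ are completions of free $\Lambda$-modules. Completed base change to a small closed polydisc $\mathbb B$ about the origin gives a complex $\mathbf P$ of orthonormalisable Banach $\mathcal O(\mathbb B)$-modules. We shrink $\mathbb B$ freely, and write $\mathcal O$ for its local ring at the origin.

Sequences of morphisms in the derived categories induce homotopy classes of maps on $\mathbf P$, and cones give cones. The construction applies equally to $V_\lambda$ (omitting $\kappa$), to $X_K$ and $\widetilde X$, to boundaries, and to compact supports.

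Let $\mathbf T$ be the commutative algebra generated by:

- sequences of integral spherical Hecke operators;
- the operators from $T^+$ at the overconvergent places, and the central operators at $p$;
- the symmetric Laurent polynomials in the commuting operators $X_{\mathfrak q,i}$ of [ACC+23, §2.2].

It acts on $\mathbf P$ up to homotopy. Put
$$\mathrm{disc}=\prod_{\mathfrak q}\prod_{i<j}(X_{\mathfrak q,i}-X_{\mathfrak q,j})^2,\qquad Z=U_p\cdot\mathrm{disc}.$$
For algebraic coefficients, $U_p$ may be omitted.

**Lemma 4.2.** *Let $x:\mathbf T\to E$ be a character with $x(Z)\ne0$. There is a $\mathbf T$-stable decomposition $\mathbf P=\mathcal P_x\oplus\mathbf P'$ in the derived category with the following properties.*

(i) *$\mathcal P_x$ is perfect, and $x$ is the only eigensystem in its fibre at the origin.*

(ii) *Every $\mathbf T$-equivariant map from $H^*(\mathbf P')$ to a finite $\mathcal O$-module supported at $x$ is zero.*

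(iii) *The decomposition is compatible with specialisation and with equivariant long exact sequences.*

(iv) *The degree $i$ cohomology of the fibre of $\mathcal P_x$ at the origin embeds in a sum of copies of the finite slope degree $i$ cohomology at level $K$. The embedding is equivariant away from the $Q_m$.*

*Proof.* At the origin, the Iwahori–Hecke algebra at $\mathfrak q$ is, modulo $p^m$, the group algebra of $\mathbb Z^n\rtimes S_n$. The element $\mathbf e=\sum_{w\in S_n}w$ is the composite of the trace to hyperspecial level with restriction.

Write $\prod_{i<j}(X_i-Y_j)=\sum_k a_k(X)b_k(Y)$. Substituting $Y=wX$ gives zero unless $w=1$. Hence
$$\sum_k a_k\,\mathbf e\,b_k=\prod_{i<j}(X_i-X_j).$$
So, on the fibre of $\mathbf P$ at the origin, $\mathrm{disc}$ factors up to homotopy through finitely many copies of the ultrapower of the level $K$ complex. This will give (iv). The ultrapower of a compact operator over $E$ is compact. Thus $Z$ is homotopic on this fibre to a compact operator.

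Let $z$ range over a small disc about $x(Z)$, and let $\mathcal K$ be the cone of $Z-z$ over the product of this disc with $\mathbb B$. By Riesz theory, its central fibre has finite-dimensional cohomology. Closed subspaces of Banach spaces over $E$ are complemented, so this fibre retracts onto its cohomology. After shrinking, the homological perturbation series converges, and $\mathcal K$ is homotopy equivalent to a bounded finite free complex.

Over the origin of $\mathbb B$, the support of $\mathcal K$ is contained in $\{z=x(Z)\}$. By Weierstrass preparation, after shrinking $\mathbb B$ the complex $\mathcal K$ is killed by a Weierstrass polynomial $W(z)$. In particular it is perfect over $\mathcal O(\mathbb B)$.

The natural map $\mathbf P\to\mathcal K$ induces a quasi-isomorphism on the cones of $W(Z)$. Indeed, both cones compute the cone of $Z-z$ on $\mathbf P\otimes\mathcal O(\mathbb B)[z]/W$. So $W(Z)$ is invertible on the fibre of this map and nilpotent on $\mathcal K$. The triangle therefore splits, canonically for operators commuting with $Z$.

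The algebra generated by $\mathbf T$ on $\mathcal K$ is finite over the Henselian ring $\mathcal O$. Let $\mathcal P_x$ be its local summand at $x$. Part (ii) follows from Krull's intersection theorem, and the other assertions follow from the construction. ∎

The *patched eigenvariety* $\mathcal Z$ is the reduced germ defined by the $\mathcal O$-algebra that $\mathbf T$ generates on $H^*(\mathcal P_x)$. It is finite over $\mathbb B$.

For $\mathrm{GL}_n$, we always take $x$ to be of finite slope, and to agree away from $p$ with the $\omega$-limit of the eigenvalues of $\pi$. Lemma 4.1 then gives $x(Z)\ne0$.

### 4.3. Galois representations

Put $G_m=G_{F,S\cup Q_m}$. Let $P_m$ be the maximal pro-$p$ quotient of the kernel of $\bar\rho$ on $G_m$, and let $\overline G_m\supset P_m$ be the corresponding quotient of $G_m$. Since $|Q_m|$ is constant, the number of generators of $P_m$ is bounded. Writing $\Phi^k$ for the Frattini series, set
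$$\Gamma=\varprojlim_k\prod\nolimits_\omega\overline G_m/\Phi^k(P_m).$$
This is a finitely generated profinite group. It receives maps from the decomposition groups at $S$, and contains the limits $\tau_{\mathfrak q}$ of generators of tame inertia.

For $w\in S$, let $\mathcal X_w$ be the germ of the framed deformation space of $\rho|_{G_{F_w}}$ with fixed determinant. Put $g=(n-1)|Q|-(n^2-1)f$.

**Proposition 4.3.**

(i) *$\mathcal Z$ carries a continuous pseudocharacter of $\Gamma$ compatible with the Hecke operators. The same holds for $\widetilde G$, with $\Gamma$ enlarged to allow ramification at $\ell$.*

(ii) *For $\mathrm{GL}_n$, this is the trace of a family of representations $\rho_y$ deforming $\rho$. The determinant is constant, as is $\delta_1\cdots\delta_n$ at each overconvergent place. The two agree under local class field theory.*

(iii) *Let $\mathcal Z^\square$ be the product of $\mathcal Z$ with the germ of $\mathrm{PGL}_n^S$ at the identity. There is a map*
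$$\mathcal Z^\square\longrightarrow\prod_{w\in S}\mathcal X_w\times\mathbb A^g$$
*on whose central fibre the family $\rho_y$ and the framings are constant. It is given by the same formulas for all our coefficient modules.*

*Proof.* (i) For $\gamma=(\gamma_m)\in\prod_\omega G_m$, choose primes $w_m$ whose Frobenius elements approximate $\gamma_m$ sufficiently closely. Put $T(\gamma)=(T_{w_m})\in\mathbf T$.

Apply Fact (A) at a level trivialising the $m$th coefficient system. By Hochschild–Serre, each pseudocharacter identity holds modulo $\mathfrak m^k$ on cohomology, after raising to a power independent of $m\ge k$. So the identities hold at every point of $\mathcal Z$. For $\overline X$, we use that its patched cohomology is a summand of that of $X$, by integration along the torus fibres.

The idempotents cutting out $\bar\rho$ in the finite Hecke algebras define an element of $\mathbf T$. It equals $1$ at $x$, hence on $\mathcal Z$. We may therefore replace $G_m$ by $\overline G_m$ [Che14, Lemma 3.8].

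In a pro-$p$ group with $a$ generators, every element of the Frattini subgroup is a product of one $p$th power and $a$ commutators. It follows that the representation at each point factors continuously through $\Gamma$. The functions $T(\gamma)$ are power-bounded, so they lie in a compact set after shrinking $\mathcal Z$. Continuity in the family follows. The argument for $\widetilde G$ is the same.

(ii) The family exists because $\rho$ is absolutely irreducible. The central characters of $\chi_s$ and $\kappa$ are trivial. So, up to constants, the central Hecke operators act through a fixed finite ray class group. They are therefore constant on the connected germ $\mathcal Z$, and given by the central character of $\pi$.

(iii) Let $A$ be a lattice in $\mathrm{ad}^0\rho$. For each $k$ and $\omega$-almost all $m$, we have $H^1(\Gamma,A/\varpi^k)=H^1(G_m,A/\varpi^k)$.

Apply the Greenberg–Wiles formula with the zero condition at $S$ and no condition at $Q_m$. By Lemma 4.1, the dual Selmer group has order bounded independently of $k$. Each place of $Q_m$ contributes $n-1$, and each complex place contributes $-(n^2-1)$. Letting $k\to\infty$, the classes in $H^1(\Gamma,\mathrm{ad}^0\rho)$ that are trivial at $S$ form a space of dimension at most
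$$g-\sum_{w\in S}h^0(F_w,\mathrm{ad}^0\rho).$$
After adding framings, the relative tangent space has dimension at most $g$. Choose $g$ functions of traces and framing coordinates that span its dual. Nakayama's lemma gives the assertion. ∎

## 5. Local–global compatibility on patched eigenvarieties

**Theorem 5.1.** *Let $\mathcal Z$ be a patched eigenvariety for $\mathbf D(\bar v_0,\xi)$, with $\xi\in\Xi(\bar v_0)$. For every $y\in\mathcal Z$ sufficiently close to $x$:*

(i) *$(\rho_y|_{G_{F_w}},\delta_{y,w})$ is weakly trianguline for both places $w\mid\bar v_0$;*

(ii) *$\rho_y$ is semistable with weights $h$ at the other $p$-adic places;*

(iii) *if every $\rho_y(\tau_{\mathfrak q})$ is trivial, then $s(y)=0$.*

It suffices to treat the support of one group $H^i(\mathcal P_x)$, and one place $\bar v_1\ne\bar v_0$ in (ii).

### 5.1. Degree shifting

For a set $\Sigma$ of $p$-adic places of $F^+$, let $d_\Sigma$ be the sum of their local degrees. Start with $\{\bar v_0\}$ and add places other than $\bar v_1$, one at a time. By Set-up 2.1 and the bound $i\le(n^2-1)f$, we reach a set $\Sigma$ with
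$$b-n^2d_\Sigma=i+j,\qquad1\le j\le f-1.$$

Choose a place $v$ above each $\bar v\in\Sigma$. Let $\theta$ be a power of $\prod N_{F_v/\mathbb Q_p}\circ\det$ that is close to $1$ on $K_p$. Introduce a new variable $u$ and the character $\theta^u$. We choose the sign of the power so that large positive integers $u$ give dominant weights below.

Let $\mathbf M$ be $\mathbf D(\bar v_0,\xi)$ twisted by the algebraic part of $\psi$. Define a coefficient module $\widetilde{\mathbf D}$ for $\widetilde G$ as follows.

- Outside $\Sigma$, it is the algebraic representation whose $U$-invariants are $\mathbf M$.
- At $\bar v_0$, it is a distribution module for the Borel subgroup.
- At the other places of $\Sigma$, it is a distribution module for $P$.

At $\Sigma$, the inducing weight is that of $\mathbf M\otimes\theta^u$, corrected by the character of $M$ on the top cohomology of $U$.

Choose a level $\widetilde K$ decomposed with respect to $P$, Iwahori above $p$ and hyperspecial outside $S\cup\{\ell\}$. We require that $K'=\widetilde K\cap M$ lie in $K$ and be killed by $\psi_0\circ\det$. At $Q_m$, use Iwahori level and the character $\chi_s$.

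The unnormalised Satake map, twisted by $\psi$, sends $x$ to an eigensystem $\tilde x$ with Galois representation $\rho_1\oplus\rho_2$. It sends the parameters at the two places above $\bar v_0$ to the concatenation of the parameters of the two blocks. This is the calculation for the closed Bruhat cell in [ACC+23, §5.4].

By (G1), Lemma 4.2 applies to $\tilde x$. Write $\widetilde{\mathcal P}$, $\widetilde{\mathcal P}_c$ and $\widetilde{\mathcal P}_\partial$ for the resulting perfect complexes over the $(s,\kappa,u)$-polydisc. By Fact (B) and (G2):
$$\widetilde{\mathcal P}\text{ has Tor-amplitude in degrees }\ge b,\qquad\widetilde{\mathcal P}_c\text{ has Tor-amplitude in degrees }\le b.\tag{5.1}$$

**Lemma 5.2.** *There is a Hecke-equivariant surjection $H^b(\widetilde{\mathcal P})\to H^i(\mathcal P_x)$, where $u$ acts by zero on the target.*

*Proof.* Let $X_P$ be the part of the Siegel boundary stratum indexed by the identity double coset. Suppressing $Q_m$ and $\chi_s$, we construct maps
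$$H^b(\partial\widetilde X,\widetilde{\mathbf D})\to H^b(X_P,\widetilde{\mathbf D})\to H^{i+j}(X_{K'},\mathbf M\otimes\theta^u)\to H^{i+j}(X_K,\mathbf D)\to H^i(\overline X_K,\mathbf D).$$
They come from morphisms in the derived category with denominators independent of $m$, so they can be patched.

*The first map* is restriction. It is equivariant for spherical operators and for positive elements [ACC+23, §2.1]. Since $P$ is maximal, $X_P$ is open in the boundary. So the image contains the image of compactly supported cohomology.

*The second map.* Let $\Pi$ be the cohomology complex of $X_{K'}$ at infinite level at $p$, and put $U_0=\widetilde K_p\cap U$. As in [ACC+23, §5.4],
$$R\Gamma(X_P,\widetilde{\mathbf D})=R\Gamma(K'_p\ltimes U_0,\Pi\otimes\widetilde{\mathbf D}),$$
and likewise with compact supports. Write $U_0=U_\Sigma\times U^\Sigma$, and restrict to $K'_p\ltimes U_\Sigma$. Outside $\Sigma$, project $M$-equivariantly onto the $U$-invariants. At $\Sigma$, integrate distributions along $U$. Finally, pass to the top cohomology of $U_\Sigma\cong\mathbb Z_p^{n^2d_\Sigma}$.

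This map is Hecke-equivariant, since corestriction is an isomorphism on top cohomology. It has a right inverse, which is also defined with compact supports. At $\Sigma$, use the Dirac measure along $U$ and the Gysin map for $U_\Sigma$. Outside $\Sigma$, use inflation and the inclusion of the $U$-invariants. We do not need this inverse to be Hecke-equivariant.

*The last two maps.* The third map sets $u=0$, removes the twist by $\psi$, and takes the trace to level $K$. For the fourth, note that homomorphisms from the units to $E$ give Hecke-invariant classes in $H^1(X_K,E)$, via the determinant. These classes span $H^1$ of the torus fibre.

One such class is $\eta=\log\theta$. It is non-zero on the fibre by Dirichlet's unit theorem, since $\Sigma$ is non-empty and omits a place. Extend it to a basis $\eta=\eta_1,\dots,\eta_{f-1}$. The fourth map is cup product with $\eta_{j+1}\cdots\eta_{f-1}$, followed by integration along the fibre.

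The cocycle $(\theta^u-1)/u$ lifts $\eta$ to a class with coefficients $\theta^u$. So for $z\in H_c^i(\overline X_K,\mathbf D)$, the class $z\,\eta_1\cdots\eta_j$ lifts in the variable $u$. The fourth map sends it to a fixed non-zero multiple of the image of $z$.

The image of the patched composite therefore contains the image of $H^i_c$. Since $\rho$ is irreducible, Fact (A) and Lemma 4.2(iv) show that the boundary of $\overline X$ has no $x$-part. Thus the composite surjects onto $H^i(\mathcal P_x)$. By Lemma 4.2(ii), it factors through $H^b(\widetilde{\mathcal P}_\partial)$. Finally, (5.1) shows that $H^b(\widetilde{\mathcal P})$ surjects onto this group. ∎

### 5.2. A dense set of semistable points

Let $\widetilde{\mathcal Z}$ be the reduced Hecke support of $H^b(\widetilde{\mathcal P})$. Let $r_z$ be the semisimple representation at a point $z$, and let $\tilde\delta_z$ be its parameter at $\bar v_0$.

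**Lemma 5.3.** *There is a Zariski-dense set of $z\in\widetilde{\mathcal Z}$ at which:*

- *$(r_z,\tilde\delta_z)$ satisfies the hypothesis of Lemma 3.2(i) at $\bar v_0$;*
- *$r_z$ is semistable with fixed weights at $\bar v_1$;*
- *the eigenvalues of $r_z(\tau_{\mathfrak q})$ are given by $\chi_s$.*

*Proof.* By (5.1), the module $H^b(\widetilde{\mathcal P})$ is torsion-free. So every component of $\widetilde{\mathcal Z}$ is finite and surjective over the polydisc. We may assume that the slopes are constant on $\widetilde{\mathcal Z}$.

*Choice of weights.* Consider the values of $(\kappa,u)$ that give dominant algebraic weights $\tilde\lambda$, with $u$ large and with widely spaced entries at $\bar v_0$.

Place a totally real unit $\epsilon$ in the centre of a factor $\mathrm{GL}_a$ of a proper Levi subgroup. It acts on each Kostant constituent of the nilpotent cohomology of $V_{\tilde\lambda}$ by a scalar $\prod_\tau\tau(\epsilon)^{m_\tau}$. Up to a constant, $m_\tau$ is the sum of $a$ entries of $\tilde\lambda_\tau$ minus the sum of $a$ others.

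For $\tau$ above $\bar v_0$, this is a non-constant affine function of $(\kappa,u)$. For $\tau$ above $\bar v_1$, it is constant. After discarding finitely many hyperplanes, $(m_\tau)$ is never parallel. Then some unit acts on each constituent by a scalar different from $1$. The remaining weights are Zariski dense; fix one of them.

*Reduction to cusp forms.* Let $\widetilde K_1(Q_m)$ be the kernel of the diamond quotient, and let $V^\circ\subset V_{\tilde\lambda}$ be a lattice. Central elements act trivially on group cohomology. So the boundary cohomology at this level, with coefficients $V^\circ$, is killed by a fixed power of an operator
$$\Theta=p^{a_0}\prod_k(c_k[\epsilon_k]-1).$$
Here the $c_k\ne1$ are the scalars above, and the $[\epsilon_k]$ are diamond operators. The factor $p^{a_0}$ kills the torsion in the nilpotent cohomology, which depends only on the level at $p$. All these bounds are independent of $m$. In the limit, $\Theta$ is a function of $s$ with $\Theta(0)\ne0$.

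Since $\tilde\lambda$ is regular at a real place, cohomological discrete representations are tempered there. They are therefore cuspidal, by Wallach's criterion [Wal84, Clo93]. So the rational interior cohomology is cuspidal.

Let $I_m$ be the ideal of Hecke and diamond operators vanishing on all cuspidal eigensystems of this weight and level. Then a fixed power of $C\Delta\Theta I_m$ kills $H^*(\widetilde X_{\widetilde K_1(Q_m)},V^\circ)$. Outside degree $b$, this follows from Fact (B) and the boundary sequence. The torsion in degree $b$ comes from degree $b-1$ with finite coefficients. The rest is cuspidal up to $\Theta$. By Hochschild–Serre, a fixed power also kills the cohomology of $V^\circ\otimes\chi_s$ modulo powers of $\varpi$.

Now let $z$ lie over $(s,\tilde\lambda)$, with $\Theta(s)\ne0$. On the kernel of $\widetilde{\mathbf D}\to V_{\tilde\lambda}$, the norm of $U_p$ tends to zero as the spacing grows; this is the usual control estimate [Han17, BW20]. So $z$ occurs in the patched cohomology of $V_{\tilde\lambda}\otimes\chi_s$. It follows that $z$ kills $\prod_\omega I_m$.

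*Local properties.* By Fact (C), the relation for tame inertia holds modulo each $I_m$, hence at $z$.

The groups $\overline G_m$ are all quotients of one finitely generated profinite group, compatibly with any given decomposition group at $p$. In the corresponding space of Lemma 3.3, the point $z$ lies in the Zariski closure of the cuspidal points. By Fact (C) and that lemma, $r_z$ is semistable at $\bar v_0$ and $\bar v_1$ with the expected weights. Its Frobenius eigenvalues at $\bar v_0$ are those prescribed by $\tilde\delta_z$.

The slopes are bounded and the weights at $\bar v_0$ are widely spaced. So $N=0$ there, and weak admissibility forces the prescribed flag to be non-critical. Moreover, $\alpha_1\cdots\alpha_c$ is the unique eigenvalue of smallest valuation on the $c$th exterior power. This verifies the hypothesis of Lemma 3.2(i). ∎

### 5.3. Proof of Theorem 5.1

By [BC09, Lemma 7.8.11], a modification of a finite cover of $\widetilde{\mathcal Z}$ carries a family of representations with the given pseudocharacter. This family is semisimple on a dense open set.

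Apply Lemma 5.3, Lemma 3.2(i) and [BC08], and then pass to semisimplifications using Lemma 3.2(ii). We find that, at *every* point $z$, the representation $r_z$ is weakly trianguline at $\bar v_0$ and semistable with fixed weights at $\bar v_1$. It also satisfies the relation for tame inertia.

By Lemma 5.2, each $y$ in the support of $H^i(\mathcal P_x)$ gives such a point, with
$$r_z=(\rho_y\otimes\psi)\oplus(\rho_y\otimes\psi)^{c,\vee}\varepsilon^{1-2n}.$$
Part (iii) follows. So does (ii), since the weights of $\rho_y$ vary continuously in a finite set.

For (i), write $D(r_z)=D_1\oplus D_2$, where $D_1$ is the block belonging to the first $n$ parameters. Take a triangulation as in Definition 3.1 that is compatible with this decomposition. If $\mathrm{Fil}_n\cap D_1$ has rank $a$, then
$$H^0\Big(\textstyle\bigwedge^aD_1\otimes\bigwedge^{n-a}D_2\otimes(\tilde\delta_1\cdots\tilde\delta_n)^{-1}\Big)\ne0.$$

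By Proposition 4.3(ii), we have $\det D_1=\mathcal R(\tilde\delta_1\cdots\tilde\delta_n)$. So for $a<n$, the displayed group vanishes at $x$ by (G3). By semicontinuity it vanishes near $x$. Hence $\mathrm{Fil}_n=D_1$.

Our choice of $k_0$ separates the Sen weights of the two blocks near $x$. Each block is therefore weakly trianguline with its own parameter. Untwisting and dualising gives (i) at both places. ∎

## 6. The monodromy operator

### 6.1. The classical patched module

Let $\mathcal P^{\rm cl}$ be the patched complex with coefficients $V_\lambda$, localised at $\pi$ away from $p$. Let $\mathcal Z^{\rm cl}$ be its support.

The Iwahori–Hecke algebras above $p$ act on its cohomology. For $\bar v\mid p$, the complex decomposes into summands $\mathcal P^{\rm cl}_\chi$, indexed by the eigensystems $\chi$ of $T^+$ on $\pi$ at the two places above $\bar v$.

**Lemma 6.1.** *The complex $\mathcal P^{\rm cl}_\chi$ is an iterated cone of the complexes $\mathcal P(\bar v,\xi)|_{\kappa=1}$ attached to $\mathbf D(\bar v,\xi)$, for $\xi\in\Xi(\bar v)$. Each is localised at the parameter with algebraic part given by $\xi$ and smooth part given by $\chi$.*

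*Proof.* Take the analytic de Rham complex of the polydisc underlying $\mathbf D^B$, tensor it with $V_\lambda^\vee$, and augment it by $V_\lambda^\vee$. The duals of its de Rham terms have finite equivariant filtrations with graded pieces $\mathbf D^B(\xi)$, for $\xi\in\Xi(\bar v)$.

The element defining $U_p$ contracts the polydisc by a factor $p$. By the Poincaré lemma, it acts null-homotopically on the augmented complex, with a bounded homotopy. Filtering by cell dimension, $U_p$ is nilpotent on the cohomology of the associated patched total complex. So the finite slope part of that complex vanishes. ∎

Each point of $\mathcal Z^{\rm cl}$ thus occurs on an overconvergent eigenvariety, for any choice of $\bar v$. Apply Theorem 5.1 with varying $\bar v$. We find that $\rho_y$ is semistable with weights $h$ at every $p$-adic place. By Lemma 3.2(iii), its Frobenius eigenvalues are given by the Iwahori–Hecke action.

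Put
$$\mathcal X=\prod_{w\mid p}\mathcal X_w^{\rm st}\times\prod_{w\in S,\ w\nmid p}\mathcal X_w\times\mathbb A^g.$$
For $w\nmid p$, the space $\mathcal X_w$ is equidimensional of dimension $n^2-1$ [Gee11, Theorem 2.1.6]. With Proposition 3.4, this shows that $\mathcal X$ is equidimensional of dimension
$$d_\infty=|S|(n^2-1)+fn(n-1)+g=|S|(n^2-1)+(n-1)|Q|-\ell_0.$$

By Proposition 4.3(iii) and Theorem 5.1(iii), the map $\mathcal Z^{\rm cl,\square}\to\mathcal X$ has a one-point central fibre. It is therefore finite. The same holds for overconvergent eigenvarieties, using the unrestricted deformation spaces at $v,v^c$ and recording the parameters $\delta$ as well.

**Proposition 6.2.** *The complex $\mathcal P^{\rm cl}$ has a single non-zero cohomology group $\mathcal M$, which is Cohen–Macaulay. The image of $\mathcal Z^{\rm cl,\square}$ is a non-empty union of components of $\mathcal X$.*

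*Proof.* Restriction from level $K$ shows that $\mathcal P^{\rm cl}\ne0$. By Fact (D) and Lemma 4.2(iv), its Tor-amplitude has length at most $\ell_0$. Its base is regular of dimension $(n-1)|Q|$. By the finiteness above, its support has codimension at least $\ell_0$.

By [CG18, Lemma 6.2], its cohomology lies only in the top degree, and is Cohen–Macaulay of codimension $\ell_0$. Hence $\mathcal Z^{\rm cl,\square}$ is equidimensional of dimension $d_\infty$. ∎

Call the components in this image *automorphic*. Fix $v\mid p$, and let $\mu$ be the type of $\mathrm{rec}^T(\pi_v)$. By genericity, this is the partition $\mu$ of §3.2.

**Lemma 6.3.** *Suppose that, at a point of $\mathcal Z^{\rm cl}$, the Frobenius eigenvalues at $v$ form segments of lengths $\nu_i$ in distinct $q_v^{\mathbb Z}$-cosets. Then $\nu\ge\mu$.*

*Proof.* Identify the finite Hecke algebra with $E[S_n]$. A simple constituent of the fibre of $\mathcal M$ at this point is parabolically induced from the Levi of type $\nu$. As an $S_n$-module, it is therefore induced from $S_\nu$. It has non-zero invariants under $S_{\nu^t}$, since suitable conjugates of $S_\nu$ and $S_{\nu^t}$ intersect trivially. So $\mathcal M$ has such invariants.

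By Nakayama's lemma, Lemma 4.2(iv) and Fact (D), so does $\pi_v^{\rm Iw}$. As $\pi_v$ is generic, this module is $\mathrm{Ind}_{S_\mu}^{S_n}\mathrm{sgn}$. It has $S_{\nu^t}$-invariants only if $\mu\le\nu$, by Mackey's formula and the Gale–Ryser theorem. ∎

### 6.2. Proof of Theorem A

Suppose that the type of $\rho$ at $v$ is strictly smaller than $\mu$.

*Step 1: choice of a point.* Fix an automorphic component $\prod_wA_w\times\mathbb A^g$. Vary $A_v$ among the components of $\mathcal X_v^{\rm st}$, keeping the other factors fixed. By Proposition 3.4(i) and Lemma 6.3, some choice is not automorphic.

A complete intersection germ is connected in codimension one [Har62]. So an automorphic choice meets a non-automorphic one in codimension one. Let $y_v$ be a general point of such an intersection. By Proposition 3.4(ii), it is good and has type $\nu<\mu$.

For $w\ne v$, let $y_w$ be a general point of $A_w$, so that the reduced local space is smooth there. We take $y_{v^c}$ to be good. These choices give a point in the image of $\mathcal Z^{\rm cl,\square}$. Choose a point $y$ above it in the framed support of some $\mathcal P_\chi^{\rm cl}$, where $\bar v$ is the place below $v$.

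*Step 2: the weight varies freely at $y$.* By Theorem 5.1(i) and Lemma 3.2(iii), the complexes $\mathcal P(\bar v,\xi)$ with $\xi\ne\lambda$ vanish at $y$. Lemma 6.1 then gives, locally at $y$,
$$\mathcal P(\bar v,\lambda)|_{\kappa=1}\cong\mathcal P^{\rm cl}_\chi.\tag{6.1}$$

The right side is a Cohen–Macaulay module in a single degree. By Nakayama's lemma, the same is true of $\mathcal P(\bar v,\lambda)$ at $y$, and the coordinates of $\kappa$ form a regular sequence on it. Its framed support $\mathcal Z^\square$ therefore has dimension $d_\infty+2(n-1)d_v$ at $y$. Every branch through $y$ dominates the weight space.

*Step 3: comparison with trianguline deformations.* At $v$ and $v^c$, Lemma 3.2(iii) shows that $\delta_y$ is the parameter of a triangulation. This triangulation is strict, as the points are good.

By Step 2, the points at which all differences of Sen weights are non-integral are Zariski dense near $y$. At such a point, weak triangulinity gives a triangulation whose parameter differs from $\delta$ by algebraic characters and has the same Sen weights. Its parameter is therefore exactly $\delta$, and it is strict.

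Apply [KPX14, Corollary 6.3.10], with $y$ included in the dense set of strictly trianguline points. On a proper birational modification, the triangulations extend to a neighbourhood of every point above $y$. So each formal branch of $\mathcal Z^\square$ at $y$ maps finitely into
$$\operatorname{Spec}\big(R_v^{\rm tri}\,\widehat\otimes\,R_{v^c}^{\rm tri}\,\widehat\otimes\,R'\big).$$
Here $R'$ is the completed local ring of the remaining reduced factors of $\mathcal X$. It is a power series ring, by our choice of $y$.

By Proposition 3.5(i), this target is irreducible of dimension $d_\infty+2(n-1)d_v$. The branch has the same dimension, so it maps onto the target.

*Step 4: return to the original weight.* Set $\kappa=1$. By (6.1) and Proposition 3.5(ii), the image of $\mathcal Z^{\rm cl,\square}$ in $\mathcal X_v^{\rm st}$ contains a component at $y_v$ of generic type $\nu$. At a general point of this component, Lemma 6.3 gives $\nu\ge\mu$. This contradicts $\nu<\mu$.

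Thus $\rho$ has type $\mu$ at $v$. By §2.1, this proves Theorem A. ∎

### 6.3. Proofs of the corollaries

Suppose that $n$ is prime and that $\rho$ is irreducible but not strongly irreducible. By Clifford theory and regularity of the weights, $\rho$ is induced from a de Rham character. This character comes from an algebraic Hecke character, so all Frobenius eigenvalues at $v$ have the same complex absolute value. By semisimplified compatibility, $N=0$ on both sides of (1.1). Together with Theorem A, this proves the last assertion of Corollary B.

If $n=2$ and $\rho$ were reducible, it would be a sum of de Rham characters. These come from Hecke characters, contradicting cuspidality by the Jacquet–Shalika theorem. For $n=3$ over totally real fields, irreducibility is proved in [BH25]. Corollary B follows.

For Corollary C, the Steinberg parameter has $N^{n-1}\ne0$. In the ordinary case, $N$ is then non-zero on each two-dimensional subquotient of the ordinary filtration. So each $*_c$ is non-crystalline, and in particular non-split. ∎
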